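\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\N{{\mathbb N}}
\newcommand\VF{{\mathfrak X}^{r}}
\newcommand\KS{{\mathcal H}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cK{{\mathcal K}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\cV{{\mathcal V}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

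\title[Symmetries of time-$s$ maps of generic flows]
{Diffeomorphisms commuting with a time-$s$ map of a generic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi$ be the flow of a $C^r$ vector field, $1\le r<\infty$, on a closed
connected manifold $M$ of dimension at least $3$. We prove that for a dense set
of vector fields, every $C^r$ diffeomorphism commuting with a single map
$\Phi_s$, $s\ne0$, equals $\Phi_t$ for some $t$. This set is residual if $r=1$
or if $M$ has non-zero Euler characteristic. The case $r=1$ answers a question
of Obata on the diffeomorphism centralizer of a generic flow.
\end{abstract}

\maketitle

\section{Introduction}
Fix a closed connected smooth manifold $M$ of dimension $d\ge3$ and an integer
$r\ge1$. Let $\VF$ be the Banach space of $C^r$ vector fields on $M$, and let
$\Phi^X$, or simply $\Phi$, be the flow of $X\in\VF$. For a $C^r$
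diffeomorphism $g$ of $M$ consider three conditions, each of which implies the
next:
\begin{enumerate}
\item $g=\Phi_t$ for some $t\in\R$;
\item $g$ commutes with $\Phi_s$ for all $s\in\R$;
\item $g$ commutes with $\Phi_s$ for at least one $s\neq0$.
\end{enumerate}
The maps satisfying (2) form the \emph{diffeomorphism centralizer} of $X$. It is
called \emph{trivial} if (2) implies (1). Denote by $\cT^r\subset\VF$ the set of
fields for which even (3) implies (1).

Smale~\cite{Smale} asked whether a typical diffeomorphism commutes only with its
own powers, and Bonatti, Crovisier and Wilkinson~\cite{BCW} proved this in the
$C^1$ topology. Obata~\cite[Question~2]{Obata} posed the problem for flows: is
the diffeomorphism centralizer of a $C^1$-generic vector field trivial? Here is
our result.

\begin{thm}\label{th:main}
Suppose $d\ge3$ and $1\le r<\infty$. Then
\begin{enumerate}
\item[{\em (A)}] there is a residual set $\cR\subset\VF$ such that every
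$X\in\cR$ having a zero or a closed trajectory belongs to $\cT^r$. In
particular, $\cT^r$ is residual if $r=1$ or if the Euler characteristic of $M$
is non-zero;
\item[{\em (B)}] $\cT^r$ is dense in $\VF$.
\end{enumerate}
\end{thm}

Surfaces are treated in~\cite{Obata}, so Obata's question has an affirmative
answer in all dimensions $\ge2$.

The closest earlier result is the main theorem of~\cite{Obata}. It gives
triviality for $C^1$-generic fields with finitely many sinks and sources and at
most countably many chain recurrence classes. Hyperbolic and partially
hyperbolic flows are studied in~\cite{Sad,BFH,FH}; on time-$s$ maps see
also~\cite{BRV}. Leguil, Obata and Santiago~\cite{LOS} showed that a
\emph{vector field} commuting with a $C^1$-generic $X$ is the product of $X$ and
a first integral. That is a different problem, since commuting vector fields
account only for symmetries that lie in one-parameter groups.

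We take two ideas from~\cite{BCW}: orbits are told apart by Jacobians, and
commuting maps are sought in compact Lipschitz classes. The large derivative
property, which is obtained in~\cite{Obata} from the hypothesis on sinks and
sources, is not needed here.

The argument is divided in the following way. Section~\ref{s:prelim} fixes the
notation.

Section~\ref{s:shift}. We study maps of the form $g(y)=\Phi_{\tau(y)}(y)$,
called shifts. To a limit of shifts we attach a continuous function $\tau$ with
values in $[-\infty,\infty]$ (Lemma~\ref{lm:limit}).

Section~\ref{s:adm}. We define admissible points, where our perturbations are
effective. For a generic field they fill $M$ up to countably many trajectories
(Proposition~\ref{pr:adm}).

Sections~\ref{s:pert} and~\ref{s:prooflemma}. A rapidly oscillating change of
the divergence along finitely many arcs forces all commuting maps of bounded
norm to be close to shifts (Theorem~\ref{th:pert}).

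Section~\ref{s:inv}. We show that the maps $\Phi_s$, $s\ne0$, of a generic field
have no non-constant invariant functions of class $C^r$
(Proposition~\ref{pr:inv}).

Section~\ref{s:proofmain} assembles the proof of Theorem~\ref{th:main}, and
section~\ref{s:rem} lists the cases that it leaves open.

\section{Preliminaries}\label{s:prelim}
\subsection{Flows}
Choose a Riemannian metric on $M$ and put
$\|X\|_k=\max_{j\le k}\sup|\nabla^jX|$. The set of zeros of $X$ is $\Fix X$, and
the other points are \emph{regular}. Zeros and closed trajectories are
\emph{critical elements}. For an interval $I$ we write
$\Phi_I(y)=\{\Phi_t(y)\mid t\in I\}$. If $X_j\to X$ uniformly, then by
Gronwall's inequality $\Phi^{X_j}\to\Phi^X$ uniformly for bounded times.

Let $\KS\subset\VF$ consist of the fields whose critical elements are all
hyperbolic. By the Kupka--Smale theorem~\cite{PdM}, $\KS$ is residual. A field
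in $\KS$ has finitely many zeros and at most countably many closed trajectories.

A union of at most countably many trajectories of a flow will be called
\emph{thin}. A thin set has measure zero and topological dimension at most
$1\le d-2$. A connected $d$-manifold cannot be disconnected by a set of
dimension $\le d-2$, see~\cite[Chapter~IV]{HW}. Hence:

\begin{lem}\label{lm:thin}
If $B$ is thin and $U\subset M$ is open and connected, then $U\setminus B$ is
connected and dense in $U$. \qed
\end{lem}

\subsection{Compact sets of commuting maps}
For $K\in\N$ consider the $C^r$ diffeomorphisms $g$ such that the covariant
derivatives of $g$ and $g^{-1}$ of orders $1,\dots,r$ are bounded by $K$. Let
$\cK_K$ be the closure of this set in the uniform metric. It is compact. Its
elements are $K$-bi-Lipschitz homeomorphisms of class $C^{r-1,1}$, that is, with
Lipschitz derivatives of order $r-1$. There is a number $K'$, depending only on
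$K$, $r$ and $M$, such that for $g\in\cK_K$ the function
$$\psi_g=\log\Jac g=\log|\det Dg|$$
and its covariant derivatives of orders $\le r-1$ are essentially bounded by
$K'$.

Let $\cZ_K(X)$ be the set of $g\in\cK_K$ that commute with $\Phi^X_s$ for some
$s\in[1/K,K]$. A $C^r$ diffeomorphism satisfying condition (3) belongs to
$\cZ_K(X)$ for all large $K$. Compactness gives the following.

\begin{lem}\label{lm:usc}
If $X_j\to X$ uniformly and $g_j\in\cZ_K(X_j)$, then a subsequence of $\{g_j\}$
converges to an element of $\cZ_K(X)$. Thus for any open $\cO\subset\cK_K$ the
condition $\cZ_K(X)\subset\cO$ is $C^0$-open in $X$. \qed
\end{lem}

\section{Shift functions}\label{s:shift}
Let $g:M\to M$ be continuous and $G\subset M$. A \emph{shift function} of $g$ on
$G$ is a continuous function $\tau:G\to\R$ such that $g(y)=\Phi_{\tau(y)}(y)$
for all $y\in G$. The name, and the local formula in the next proof, are
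from~\cite[Section~3]{Maks}.

\begin{lem}\label{lm:smooth}
If $g$ is $C^r$ and $G$ is an open set of regular points, then every shift
function of $g$ on $G$ is $C^r$.
\end{lem}
\begin{proof}
Let $a=\tau(y_0)$, and let $p$ be the time coordinate of a $C^r$ flow box at
$g(y_0)$. Near $y_0$ we have $\tau=a+p\circ g-p\circ\Phi_a$.
\end{proof}

The next lemma is a variant of a proposition in~\cite{Obata}, where $g$ is a
$C^1$ diffeomorphism commuting with the flow.

\begin{lem}\label{lm:exist}
Let $X\in\KS$ and let $G$ be an open set of regular points. Suppose each point
of $G$ has a neighborhood on which $g(y)\in\Phi_{[-T,T]}(y)$ for some constant
$T$. Then $g$ has a shift function on $G$.
\end{lem}
\begin{proof}
Let $P$ be the union of the closed trajectories; it is thin. For
$y\in G\setminus P$ the equation $\Phi_t(y)=g(y)$ has a unique solution
$\tau(y)$. The function $\tau$ is locally bounded and has closed graph, so it is
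continuous on $G\setminus P$.

Take $y_0\in G$ and the corresponding $T$. The equation $\Phi_t(y_0)=g(y_0)$ has
finitely many solutions in $[-T,T]$. If $U$ is a small enough connected
neighborhood of $y_0$, then $\tau(U\setminus P)$ lies in any prescribed
neighborhood of this finite set. It is also connected, by Lemma~\ref{lm:thin}.
Hence $\tau$ has a limit at each $y_0\in G$ and extends continuously to $G$.
\end{proof}

\begin{lem}\label{lm:limit}
Let $Y_n\to X$ and $g_n\to g$ uniformly. Suppose $g_n$ has a shift function
$\tau_n$ for the flow of $Y_n$ on a set $G_n$ with thin complement. Then, after
passing to a subsequence, there is a continuous function
$\tau:M\setminus\Fix X\to[-\infty,\infty]$ such that
\begin{equation}\label{eq:conv}
\tau_n(y_n)\to\tau(y)\quad\text{whenever}\quad G_n\ni y_n\to y\notin\Fix X.
\end{equation}
If $\tau(y)$ is finite, then $g(y)=\Phi^X_{\tau(y)}(y)$.
\end{lem}
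\begin{proof}
Give $[-\infty,\infty]$ the metric $|\arctan t-\arctan t'|$. Let $y$ be regular
and $\eps>0$. The solutions of $\Phi^X_t(y)=g(y)$ form a discrete set. So there
is a finite set $F\subset\R$ that contains no solution and cuts
$[-\infty,\infty]$ into intervals of diameter less than $\eps$. For a small
connected neighborhood $U$ of $y$ and all large $n$ we have
$\Phi^{Y_n}_t(y')\ne g_n(y')$ for $t\in F$, $y'\in U$. Thus the connected set
$\tau_n(U\cap G_n)$ misses $F$, and its diameter is less than $\eps$.

Pass to a subsequence along which $\tau_n$ converges on a countable dense subset
of $\bigcap G_n$. Comparison with a point of this subset in $U$ shows that the
limit~\eqref{eq:conv} exists, depends only on $y$, and has oscillation at most
$\eps$ on $U$. The last assertion follows by passing to the limit.
\end{proof}

\section{Admissible points}\label{s:adm}
Let $x$ be a regular point of a field $Y$ with flow $\Phi$. A covector
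$\xi\in T_x^*M$ is \emph{normal} if $\xi\ne0$ and $\xi(Y)=0$. Then
$\xi_t=\xi\circ D\Phi_{-t}$ is a normal covector at $\Phi_t(x)$, and
\begin{equation}\label{eq:slow}
\bigl|\log|\xi_t|-\log|\xi_{t'}|\bigr|\le\|Y\|_1\,|t-t'|.
\end{equation}

\begin{defn}
Let $k\ge0$ and $N\ge1$ be integers and $L>0$. We write $x\in G^k_{L,N}(Y)$ if
there are a normal covector $\xi$ at $x$ and times $-N\le a<b\le N$ such that
the function $W(t)=|\xi_t|^{-k}$ satisfies
\begin{equation}\label{eq:adm}
\int_a^bW(t)\,dt>L\bigl(W(a)+W(b)\bigr).
\end{equation}
The points of $G^k_L(Y)=\bigcup_NG^k_{L,N}(Y)$ are called \emph{admissible}.
\end{defn}
The condition $x\in G^k_{L,N}(Y)$ is open in $x$ and $Y$ jointly, for the $C^1$
topology on fields. The set $G^k_L(Y)$ is open and invariant.

\begin{prop}\label{pr:adm}
Let $Y\in\KS$. Every point outside $G^k_L(Y)$ lies on a critical element or on a
one-dimensional stable or unstable manifold of a zero. In particular,
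$M\setminus G^k_L(Y)$ is thin.
\end{prop}
\begin{proof}
For $k=0$ all regular points are admissible. Let $k\ge1$, and let $x$ be regular
and not admissible. We begin with an argument familiar from the theory of
exponential dichotomies~\cite{Coppel}.

Fix a normal covector $\xi$ at $x$ and $t\in\R$. The function
$F(u)=\int_{t-u}^{t+u}W$ satisfies $F\le LF'$ for $u>0$. By~\eqref{eq:slow},
$F(1)\ge2e^{-k\|Y\|_1}W(t)$. Hence for $u\ge1$
$$W(t-u)+W(t+u)=F'(u)\ge 2L^{-1}e^{-k\|Y\|_1}e^{(u-1)/L}\,W(t).$$
So there is $T>0$, independent of $\xi$, such that the numbers $p_j=|\xi_{jT}|$
satisfy $\min(p_{j-1},p_{j+1})\le p_j/2$ for all $j\in\Z$. It follows by
induction that
\begin{equation}\label{eq:halve}
p_{j-1}>p_j/2\quad\Longrightarrow\quad p_{i+1}\le p_i/2\ \text{ for all }i\ge j,
\end{equation}
and symmetrically in the past. Therefore $\xi_t\to0$ as $t\to+\infty$ or as
$t\to-\infty$. A vector space is not a union of two proper subspaces, so one
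alternative holds for all $\xi$. Reversing time, we may assume it is the first.

For each unit $\xi$ the hypothesis of~\eqref{eq:halve} then holds for some $j$.
It is open in $\xi$ and persists for larger $j$, so one $j$ serves for all
$\xi$. Passing to the limit set $\omega(x)$, we get $C,\lambda>0$ such that
\begin{equation}\label{eq:decay}
|\eta_t|\le Ce^{-\lambda t}|\eta|,\qquad t\ge0,
\end{equation}
for every normal covector $\eta$ at every regular point of $\omega(x)$. There
are three cases.

{\bf (1)} \emph{$\omega(x)$ contains no zeros.} By~\eqref{eq:decay} and duality,
long backward Poincar\'e maps along $\omega(x)$ are strong contractions on
transversal discs of a fixed radius. Take $z$ in a minimal subset of
$\omega(x)$. A long and close backward return of $z$ contracts such a disc into
itself. So the backward trajectory of $z$ converges to a repelling closed
trajectory $\gamma$. Then $\gamma\subset\omega(x)$, which for a repeller means
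$x\in\gamma$.

{\bf (2)} \emph{$\omega(x)$ is a single zero $p$.} If $\dim W^s(p)\ge2$, choose
$v\in T_xW^s(p)$ not parallel to $Y$ and a normal $\xi$ with $\xi(v)=1$. Then
$1=\xi_t(D\Phi_tv)\to0$, which is absurd. So $\dim W^s(p)=1$.

{\bf (3)} \emph{$\omega(x)$ contains a zero $p$ and some other point.} Then $p$
is a saddle and $\omega(x)$ contains a point $z\in W^u(p)\setminus\{p\}$. A
non-zero covector $\eta$ annihilating $T_zW^u(p)$ is normal. The covectors
$\eta_{-t}$ annihilate $TW^u(p)$ and their base points tend to $p$. At $p$ the
annihilator of the unstable space is dual to the stable space, so it is
contracted in backward time. Thus $\eta_{-t}\to0$ as $t\to+\infty$. This
contradicts the inequality $|\eta|\le Ce^{-\lambda t}|\eta_{-t}|$ given
by~\eqref{eq:decay}.
\end{proof}

\section{Perturbations that force shifts}\label{s:pert}
For $Y\in\KS$ let $\cS_K(Y)$ be the set of $g\in\cZ_K(Y)$ that have a shift
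function on an open invariant set with thin complement. Given $K\in\N$ and
$\delta,R>0$, put
\begin{equation}\label{eq:L}
L=L(K,\delta,R)=4^rK'e^{rRK}/\delta .
\end{equation}

\begin{thm}\label{th:pert}
Let $Y\in\KS$ and $\|Y\|_1+\delta\le R$. There are fields $Y_j$ with
$\|Y_j-Y\|_r\le\delta$ and $\|Y_j-Y\|_{r-1}\to0$ that have the following
property. If $g$ is a limit point of a sequence $g_j\in\cZ_K(Y_j)$, then for
every $N$
\begin{equation}\label{eq:bounded}
g(y)\in\Phi^Y_{[-T,T]}(y)\quad\text{for all }y\in G^{r-1}_{L,N}(Y),
\end{equation}
where $T=2(N+K+1)$. In particular, $g\in\cS_K(Y)$.
\end{thm}

We deduce this from a statement about one point, whose proof occupies
section~\ref{s:prooflemma}.

\begin{lem}\label{lm:point}
Let $Y\in\VF$, $\|Y\|_1\le R$, $x\in G^{r-1}_{L,N}(Y)$, and $\Theta=N+K+1$.
Suppose $t\mapsto\Phi^Y_t(x)$ is injective on $[-\Theta,\Theta]$, with image
$\Gamma$. Then for each $\eps>0$ there is $Z\in\VF$, supported in the
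$\eps$-neighborhood of $\Gamma$, such that $\|Z\|_r\le\delta$,
$\|Z\|_{r-1}\le\eps$, and
\begin{equation}\label{eq:near}
\dist\bigl(g(x),\Phi^Y_{[-2\Theta,2\Theta]}(x)\bigr)<\eps
\quad\text{for all }g\in\cZ_K(Y+Z).
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{th:pert}]
Choose a sequence $\{x_i\}$ dense in $G=G^{r-1}_L(Y)$, whose points lie on
pairwise distinct non-closed trajectories. Let $N_i$ be the least $N$ with
$x_i\in G^{r-1}_{L,N}(Y)$. Put $T_i=2(N_i+K+1)$ and
$\Lambda_i=\Phi^Y_{[-T_i,T_i]}(x_i)$.

Fix $j$ and take neighborhoods of $\Lambda_1,\dots,\Lambda_j$ with disjoint
closures. Apply Lemma~\ref{lm:point} successively at $x_1,\dots,x_j$, each time
to the field already obtained and with support in the corresponding
neighborhood. At the $i$-th step that field coincides with $Y$ near $\Lambda_i$,
so the hypotheses hold. We can thus arrange that
\begin{equation}\label{eq:xi}
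\dist(g(x_i),\Lambda_i)<1/j
\end{equation}
for all $g$ in the set $\cZ_K$ of the new field. By Lemma~\ref{lm:usc} this
survives the later steps if they are small enough in $C^0$. We also keep their
total $C^{r-1}$ size below $1/j$. The supports are disjoint, so the final field
$Y_j$ satisfies $\|Y_j-Y\|_r\le\delta$.

By~\eqref{eq:xi}, a limit point $g$ sends each $x_i$ into $\Lambda_i$. The
points $x_i$ with $N_i\le N$ are dense in $G^{r-1}_{L,N}(Y)$, which
gives~\eqref{eq:bounded}. Finally, $g\in\cS_K(Y)$ by Lemmas~\ref{lm:usc}
and~\ref{lm:exist} and Proposition~\ref{pr:adm}.
\end{proof}

\section{Proof of Lemma~\ref{lm:point}}\label{s:prooflemma}
\subsection{Finite differences}\label{ss:diff}
Let $\Phi$ be the flow of $Y$, let $\Gamma=\Phi_{[-\Theta,\Theta]}(x)$ be an
embedded arc, and let $\xi$ be a normal covector at $x$. Take a smooth
transversal disc centered at $x$, with coordinates $z=(z_1,\dots,z_{d-1})$ such
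that $dz_1$ agrees with $\xi$ on its tangent space at $x$. Moving it by the
flow, we get $C^r$ coordinates $(z,t)$ on a box around $\Gamma$ in which $x=0$
and $Y=\partial/\partial t$. At the point $\Phi_t(x)$ we have $dz_1=\xi_t$.

Fix $0\le k\le r$ and $-\Theta<a<b<\Theta$, and put $W(t)=|\xi_t|^{-k}$. Choose
$v,w\in T_xM=\R^d$ such that
$$\xi(v)=\xi(w)=1,\qquad|D\Phi_av|=1/|\xi_a|,\qquad|D\Phi_bw|=1/|\xi_b|.$$
For small $\rho>0$ let $y_{ij}$ be the point with coordinates $\rho(iv+jw)$, and
set
$$
\Delta_\rho F=\rho^{-k}\sum_{i,j=0}^{k+1}(-1)^{i+j}
\binom{k+1}{i}\binom{k+1}{j}F(y_{ij}).
$$
Thus $\rho^k\Delta_\rho$ is the product of the differences of order $k+1$ with
steps $\rho v$ and $\rho w$. Note that $z_1(y_{ij})=\rho(i+j)$.

\begin{lem}\label{lm:diff}
Let $\rho\to0$ along a sequence, and let $a_\rho\to a$, $b_\rho\to b$.
\begin{enumerate}
\item[{\em (1)}] If $F_\rho(y_{ij})=(-1)^{i+j}(c+o(1))\rho^k$, then
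$\Delta_\rho F_\rho\to4^{k+1}c$.
\item[{\em (2)}] If the derivatives of order $k$ of the functions $F_\rho$ are
equicontinuous near $x$, then $\Delta_\rho F_\rho\to0$.
\item[{\em (3)}] Let $k\ge1$, and let $\psi_\rho$ be $C^{k-1,1}$ functions on
the box whose covariant derivatives of orders $1,\dots,k$ are essentially
bounded by $A$. Then
$$
\limsup\bigl|\Delta_\rho(\psi_\rho\circ\Phi_{b_\rho}-\psi_\rho\circ\Phi_{a_\rho})\bigr|
\le2^{k+2}A\bigl(W(a)+W(b)\bigr).
$$
\end{enumerate}
\end{lem}
\begin{proof}
Statement (1) is immediate. The difference of order $k$ with step $\rho w$,
divided by $\rho^k$, is an average of $\partial_w^kF$ along a segment. For $F$
of class $C^{k-1,1}$ this holds for almost all segments, which suffices by
continuity. Taking one more difference along $w$ and $k+1$ differences along
$v$, we get
\begin{equation}\label{eq:osc}
|\Delta_\rho F|\le2^{k+1}\operatorname{osc}\partial_w^kF,
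\end{equation}
where $\operatorname{osc}$ is the essential oscillation on a ball of radius
$O(\rho)$ about $x$. This proves (2).

In our coordinates $\Phi_{b_\rho}$ is a translation. Regard $w$ as a constant
field on the box. Then $\partial_w^k\psi_\rho$ is the sum of
$\nabla^k\psi_\rho(w,\dots,w)$ and a combination of covariant derivatives of
$\psi_\rho$ of orders $1,\dots,k-1$ with fixed continuous coefficients. The
second summand is equicontinuous in $\rho$, so its oscillation on a ball of
radius $O(\rho)$ about $\Phi_{b_\rho}(x)$ tends to zero. On this ball the length
of $w$ is $1/|\xi_b|+o(1)$, so the first summand is at most $AW(b)+o(1)$ in
absolute value. By~\eqref{eq:osc},
$$|\Delta_\rho(\psi_\rho\circ\Phi_{b_\rho})|\le2^{k+2}AW(b)+o(1).$$
The term with $a_\rho$ is estimated in the same way, with $v$ in place of $w$.
\end{proof}

Choose smooth functions $\beta(t)$ and $\chi(z)$ with values in $[0,1]$ and
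compact supports in $(-\Theta,\Theta)$ and $\R^{d-1}$, such that $\beta=1$ for
$|t|\le\Theta-1/2$ and $\chi=1$ near $0$. We will use the cut-off function
$$\sigma_\rho(z,t)=\beta(t)\,\chi(z/\sqrt\rho).$$
Its derivatives of order $j\le r$ are $O(\rho^{-j/2})$.

\subsection{The perturbation}
Put $k=r-1$ and $\delta'=4^{-r}\delta$. Let $\xi$ and $a_0<b_0$ in $[-N,N]$
satisfy~\eqref{eq:adm}. Smoothing a suitable multiple of the gradient of $z_1$,
we find a smooth field $E$ near $\Gamma$ such that
$$|E|\,|\xi_t|^r\le\delta'\quad\text{and}\quad\xi_t(E)\ge\tfrac12\delta'W(t)$$
at each point $\Phi_t(x)\in\Gamma$. Define
$$Z_\rho=\rho^r\sigma_\rho\sin(\pi z_1/\rho)\,E .$$
Then $\|Z_\rho\|_{r-1}=O(\rho)$. In $\nabla^rZ_\rho$ all terms tend to zero
except the one containing $(dz_1)^{\otimes r}\otimes E$. So
$\|Z_\rho\|_r\le\pi^r\delta'+o(1)<\delta$.

We claim that $Z=Z_\rho$ satisfies~\eqref{eq:near} for small $\rho$. Suppose
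not, and let $\Psi^\rho$ be the flow of $Y+Z_\rho$. Then along a sequence
$\rho\to0$ there are $g_\rho\in\cK_K$ commuting with $\Psi^\rho_{s_\rho}$, such
that
$$s_\rho\to s\in[1/K,K],\qquad g_\rho(x)\to x'\notin\Phi_{[-2\Theta,2\Theta]}(x).$$
Choose integers $p,q$ with $a=ps\in[a_0-K,a_0]$ and $b=qs\in[b_0,b_0+K]$, so
that $|a|,|b|\le\Theta-1$. Define $\Delta_\rho$ by these $a,b$, and put
$a_\rho=ps_\rho$, $b_\rho=qs_\rho$,
$$
I_\rho=\int_{a_\rho}^{b_\rho}(\dv Y)\circ\Phi_t\,dt,\qquad
J_\rho=\int_{a_\rho}^{b_\rho}\bigl(\dv(Y+Z_\rho)\bigr)\circ\Psi^\rho_t\,dt .
$$
The map $g_\rho$ commutes with $\Psi^\rho_{a_\rho}$ and $\Psi^\rho_{b_\rho}$.
Taking Jacobians and using Liouville's formula, we obtain
\begin{equation}\label{eq:cohom}
F_\rho:=J_\rho\circ g_\rho-J_\rho
=\psi_{g_\rho}\circ\Psi^\rho_{b_\rho}-\psi_{g_\rho}\circ\Psi^\rho_{a_\rho}.
\end{equation}
This holds everywhere if $r\ge2$, and almost everywhere if $r=1$. We estimate
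$\Delta_\rho F_\rho$ from each side of~\eqref{eq:cohom}.

{\bf (1)} The set $\Phi_{[-\Theta,\Theta]}(x')$ is disjoint from $\Gamma$. Hence
$J_\rho\circ g_\rho=I_\rho\circ g_\rho$ on a fixed neighborhood of $x$ for small
$\rho$, and there
$$F_\rho=(I_\rho\circ g_\rho-I_\rho)-(J_\rho-I_\rho).$$
The function $\dv Y$ is $C^k$ and the maps $g_\rho$ are bounded in $C^{k,1}$. So
the first bracket has equicontinuous derivatives of order $k$, and
Lemma~\ref{lm:diff}(2) applies to it.

The field $Z_\rho$ vanishes where $z_1\in\rho\Z$. Therefore
\begin{equation}\label{eq:same}
\Psi^\rho_t(y_{ij})=\Phi_t(y_{ij})\quad\text{for }|t|\le\Theta-3/4.
\end{equation}
Along these arcs $\sigma_\rho=1$ and
$\dv Z_\rho=(-1)^{i+j}\pi\rho^k\,dz_1(E)$. Applying Lemma~\ref{lm:diff}(1) to
the second bracket, we get
\begin{equation}\label{eq:lower}
\lim|\Delta_\rho F_\rho|=4^r\pi\int_a^b\xi_t(E)\,dt
\ge4^r\delta'\int_{a_0}^{b_0}W(t)\,dt .
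\end{equation}

{\bf (2)} If $r\ge2$, then~\eqref{eq:cohom}, \eqref{eq:same} and
Lemma~\ref{lm:diff}(3) give
$$\limsup|\Delta_\rho F_\rho|\le2^{r+1}K'\bigl(W(a)+W(b)\bigr).$$
The same bound holds for $r=1$. Indeed, $F_\rho$ is continuous, so
$|F_\rho|\le2K'$ everywhere, while $W=1$ and $\Delta_\rho$ has four terms.
By~\eqref{eq:slow}, the bound does not exceed
$4^rK'e^{rRK}(W(a_0)+W(b_0))$.

Comparing with~\eqref{eq:lower} and~\eqref{eq:L}, we find
$\int_{a_0}^{b_0}W\le L(W(a_0)+W(b_0))$. This contradicts the choice of $\xi$,
$a_0$ and $b_0$. \qed

\section{Invariant functions}\label{s:inv}
\begin{prop}\label{pr:inv}
For $X$ in a residual subset of $\VF$ the following holds. If a function
$f:M\to\R$ is both $C^1$ and $C^{r-1,1}$, and $f\circ\Phi_s=f$ for some $s\ne0$,
then $f$ is constant.
\end{prop}

We treat first integrals and eigenfunctions separately. Generic absence of first
integrals was conjectured by Thom (see~\cite{LOS}); for integrals of class $C^d$
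see Peixoto~\cite{Peixoto} and Hurley~\cite{Hurley}. We need the class $C^1$,
where Sard's theorem is not available. The alternating sums used below come from
the theory of linear superpositions, see e.g.~\cite{Sternfeld}.

\subsection{First integrals}
\begin{lem}\label{lm:integrals}
The fields having a non-constant $C^1$ first integral form a meagre subset of
$\VF$.
\end{lem}
\begin{proof}
Suppose not. Normalize the integrals by $\max|df|=1$. Since $C^1(M)$ is
separable, there is a smooth $f_0$ such that $V=\{|df_0|>1/2\}$ is non-empty and
the set
$$
S=\{X\mid Xf=0\text{ for some }f\in C^1(M)\text{ with }\sup|df-df_0|\le1/4\}
$$
is not meagre. All such $f$ have uniformly bounded differentials and satisfy
\begin{equation}\label{eq:pos}
df(\nabla f_0)\ge1/8\quad\text{on }V.
\end{equation}
The set $S$ is analytic. So it has the Baire property and is residual in a
non-empty open set $\cU$. Fix a countable family of closed balls whose interiors
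form a base of $M$, and for such a ball $B$ let $\VF_B$ be the space of fields
supported in $B$. Addition $\VF\times\VF_B\to\VF$ is continuous and open. By the
Kuratowski--Ulam theorem~\cite{Kechris} we can therefore choose
$X\in\cU\cap\KS$ such that, for each $B$, we have $X+Z\in S$ for a dense set of
$Z$ in a neighborhood of $0\in\VF_B$. Let $\Phi$ be the flow of $X$.

{\bf (1)} \emph{A wandering disc.} Take a regular point $x\in V$ and a smooth
function $h\ge0$ supported in $V$, with $h(x)>0$ and $X-h\nabla f_0\in\cU$. Let
$X_j\in S$ converge to $X-h\nabla f_0$. Up to constants and a subsequence, their
integrals $f_j$ converge uniformly to a function $f_\infty$. By~\eqref{eq:pos},
$Xf_j=(X-X_j)f_j\ge h/8-o(1)$. Hence
$$
f_\infty(\Phi_t(y))-f_\infty(y)\ge\frac18\int_0^th(\Phi_u(y))\,du,\qquad t\ge0 .
$$
So $f_\infty$ never decreases along trajectories, and it increases by a definite
amount across a flow box at $x$. As $f_\infty$ is continuous, a small
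transversal disc $\Sigma$ through $x$ meets each trajectory at most once. Fix
$t_0>0$ with $\Phi_{[0,t_0]}(\Sigma)\subset V$.

{\bf (2)} \emph{Two spaces of functions on $\Sigma$.} Let $\cA^+$ consist of the
functions $f\circ\Phi_{t_0}|_\Sigma$, where $f\in C^1(M)$ is constant on
$\Phi_{[t_0,\infty)}(y)$ for each $y\in\Sigma$. Let $\cA^-$ consist of the
functions $f|_\Sigma$, where $f\in C^1(M)$ is constant on each
$\Phi_{(-\infty,0]}(y)$. We claim that at no point do the differentials of the
elements of $\cA^+$ span $T^*\Sigma$.

Suppose $f_1,\dots,f_{d-1}$ give independent differentials on a non-empty open
set $\Sigma'\subset\Sigma$. The flow maps $\Sigma\times\R$ injectively into $M$,
which has finite volume. So $\int_0^\infty\Jac\Phi_t(y)\,dt<\infty$ for almost
all $y\in\Sigma'$. The logarithmic derivative of the integrand is bounded,
whence $\Jac\Phi_t(y)\to0$. The form $df_1\wedge\dots\wedge df_{d-1}$ is bounded
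on $M$. For $t>t_0$ it is annihilated by $X$ at $\Phi_t(y)$, and its value on
the $D\Phi_t$-image of a basis of $T_y\Sigma$ is a non-zero constant. Therefore
$\Jac\Phi_t(y)/|X(\Phi_t(y))|$ is bounded away from zero, and
$X(\Phi_t(y))\to0$. It follows that $f_1(\Phi_{t_0}(y))$ belongs to the finite
set $f_1(\Fix X)$ for almost all $y\in\Sigma'$. This is impossible for a
function without critical points. The claim follows, and it holds for $\cA^-$ in
the same way.

Near a point where the differentials of $\cA^+$ span a space of maximal
dimension $m\le d-2$, complete $m$ independent elements of $\cA^+$ to $C^1$
coordinates. No element of $\cA^+$ depends on the last coordinate. Let $H^+_u$
be the translation by $u$ in that coordinate. Repeating this for $\cA^-$ inside
the chart, we get local translations $H^\pm_u$, defined near a common point
$y_0$, that preserve all functions in $\cA^\pm$ respectively.

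{\bf (3)} \emph{A linear relation.} For small $u\in\R^d$ and $i=1,\dots,d$ put
$y_i=H^{\pm}_{u_i}(y_{i-1})$, with the sign $+$ for odd $i$ and $-$ for even
$i$. If $f^\pm\in\cA^\pm$ and $q=f^+-f^-$, then by telescoping
$$\sum_{i=1}^{d-1}(-1)^{i-1}q(y_i)=f^+(y_0)-f^{\pm}(y_d),$$
where the last sign is that of the $d$-th step. Choose $u^0$ for which the
points $y_i$ are pairwise distinct. The continuous map $u\mapsto y_d$ lowers
dimension, so there are $u\ne u'$ arbitrarily close to $u^0$ with $y_d=y_d'$.
Then
\begin{equation}\label{eq:rel}
\sum_{i=1}^{d-1}(-1)^{i}\bigl(q(y_i)-q(y_i')\bigr)=0
\quad\text{for all }q\in\cA^++\cA^-.
\end{equation}
Let $l$ be the first index with $u_l\ne u_l'$. Then $y_l\ne y_l'$, so $l<d$, and
the point $y_l$ occurs in~\eqref{eq:rel} exactly once.

{\bf (4)} \emph{The contradiction.} Take a ball $B\subset\Phi_{(0,t_0)}(\Sigma)$
from our family whose interior meets the trajectory of $y_l$, and which misses
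the trajectories of the other points in~\eqref{eq:rel}. Let $Z\in\VF_B$ and
$X+Z\in S$, with integral $f$. Since $Xf=-Zf$ vanishes outside $B$, the function
$$q(y)=f(\Phi_{t_0}(y))-f(y)=-\int_0^{t_0}df(Z)(\Phi_t(y))\,dt$$
belongs to $\cA^++\cA^-$. It vanishes at all points of~\eqref{eq:rel} other than
$y_l$, hence also at $y_l$. But $Z$ can be taken arbitrarily close to
$h_1\nabla f_0$, where $h_1\ge0$ is a small bump function in $B$ that is
positive somewhere on the trajectory of $y_l$. Then $q(y_l)<0$
by~\eqref{eq:pos}.
\end{proof}

\subsection{Eigenfunctions}
Let $\cE_n$ be the set of fields $X$ for which there are $c\in[1/n,n]$ and a
$C^{r-1,1}$ map $\theta:M\to\R/\Z$, with derivatives of orders $1,\dots,r$
essentially bounded by $n$, such that $\theta\circ\Phi_t^X=\theta+ct$ for all
$t$.

\begin{lem}\label{lm:eigen}
Each $\cE_n$ is closed and nowhere dense in $\VF$.
\end{lem}
\begin{proof}
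Closedness follows from the Arzel\`a--Ascoli theorem. Let $Y\in\KS$,
$\delta>0$, and $L=n^2/\delta$. By Proposition~\ref{pr:adm}, some
$G^r_{L,N}(Y)$ contains a point $x$ with non-closed trajectory. Take $\xi,a,b$
as in~\eqref{eq:adm}, and use the notation of section~\ref{ss:diff} with $k=r$
and $\Theta=N+1$. Choose a smooth function $e$ with
$\delta W(t)/2\le e(\Phi_t(x))\le\delta W(t)$ on $\Gamma$, and put
$$u_\rho=\rho^r\sigma_\rho\cos(\pi z_1/\rho)\,e,\qquad X_\rho=Y/(1+u_\rho).$$
As before, $\|X_\rho-Y\|_r\le\pi^r\delta\|Y\|_0+o(1)$. So it suffices to show
that $X_\rho\notin\cE_n$ for small $\rho$.

Otherwise we have $\theta_\rho$ and $c_\rho$ along a sequence $\rho\to0$, and we
may assume that $c_\rho$ converges. Lift $\theta_\rho$ to a real function on the
box. Its derivative along $Y$ is $c_\rho(1+u_\rho)$, so near $x$
$$
\theta_\rho\circ\Phi_b-\theta_\rho\circ\Phi_a
=c_\rho(b-a)+c_\rho\int_a^bu_\rho\circ\Phi_t\,dt .
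$$
Apply $\Delta_\rho$ to both sides. Lemma~\ref{lm:diff} gives
$$4^{r+1}\frac{\delta}{2n}\int_a^bW(t)\,dt\le2^{r+2}n\bigl(W(a)+W(b)\bigr),$$
contrary to~\eqref{eq:adm}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:inv}]
Let $X\notin\bigcup\cE_n$ have only constant $C^1$ first integrals, and let
$f\circ\Phi_s=f$ with $s>0$. The functions
$$f_m=\int_0^se^{-2\pi imt/s}\,f\circ\Phi_t\,dt,\qquad m\in\Z,$$
are $C^1$ and $C^{r-1,1}$, and $f_m\circ\Phi_t=e^{2\pi imt/s}f_m$. So $f_0$ and
all $|f_m|^2$ are constant. If $f_m\neq0$ for some $m>0$, then
$\theta=(\arg f_m)/2\pi$ puts $X$ into some $\cE_n$. Since
$f_{-m}=\overline{f_m}$, we get $f_m=0$ for all $m\ne0$. Hence $f=f_0/s$ is
constant.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:proofmain}
\subsection{Part (A)}
Let $\cO_{K,n}$ be the set of $X\in\VF$ for which there is $Y\in\KS$ with
$\|X-Y\|_r<1/n$ such that $\cZ_K(X)$ lies in the open $1/n$-neighborhood of
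$\cS_K(Y)$. This set is open by Lemma~\ref{lm:usc}. It is dense, because for
$Y\in\KS$ and $\delta<1/n$ it contains the fields $Y_j$ of
Theorem~\ref{th:pert} with large $j$. Define $\cR$ as the intersection of $\KS$,
of all $\cO_{K,n}$, and of the residual set of Proposition~\ref{pr:inv}.

Let $X\in\cR$ have a critical element, and let $g\in\cZ_K(X)$ be a $C^r$
diffeomorphism. There are $Y_n\in\KS$ converging to $X$ in $\VF$ and
$g_n\in\cS_K(Y_n)$ converging to $g$. Denote by $\Phi^n$ the flow of $Y_n$, and
by $\tau_n:G_n\to\R$ a shift function of $g_n$ as in the definition of
$\cS_K(Y_n)$. The map $g_n$ commutes with some $\Phi^n_{s_n}$, and we may assume
that $s_n\to s\in[1/K,K]$. Then $g$ commutes with $\Phi_s$.

The commutation gives $\tau_n\circ\Phi^n_{s_n}=\tau_n$ on non-closed
trajectories, and so on all of $G_n$. Lemma~\ref{lm:limit} provides a continuous
function $\tau:M\setminus\Fix X\to[-\infty,\infty]$. By~\eqref{eq:conv},
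$\tau\circ\Phi_s=\tau$. By Lemma~\ref{lm:smooth}, $\tau$ is $C^r$ where it is
finite. It remains to show that $\tau$ is a finite constant.

{\bf (1)} \emph{$\tau$ extends continuously to $M$.} Let $p\in\Fix X$ and
$A=DX(p)$. The limit values of $\tau$ at $p$ form a compact connected subset of
$[-\infty,\infty]$, since punctured balls are connected. Let $t$ be a finite
limit value, say $y_j\to p$ and $\tau(y_j)\to t$. From
$g(y_j)=\Phi_{\tau(y_j)}(y_j)$ we get $g(p)=p$ and $Dg(p)v=e^{tA}v$, where $v$
is a limit direction of the $y_j$. Thus
$$\det\bigl(Dg(p)-e^{tA}\bigr)=0.$$
The operator $Dg(p)$ commutes with $e^{sA}$, so it preserves the stable and the
unstable space of $A$. The determinant is therefore a product of two real
analytic functions of $t$. One has a non-zero limit at $+\infty$ and the other
at $-\infty$, so their zeros are isolated. Hence the connected set of limit
values is countable, and is a single point.

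{\bf (2)} \emph{$\tau$ is constant.} Otherwise $\tau(M)$ contains a
non-degenerate compact interval $J\subset\R$ disjoint from the finite set
$\tau(\Fix X)$. Let $h$ be a smooth function equal to $0$ on the left of $J$ and
to $1$ on its right. Then $h\circ\tau$ is a non-constant $\Phi_s$-invariant
function of class $C^r$. This is excluded by Proposition~\ref{pr:inv}.

{\bf (3)} \emph{$\tau$ is finite.} Let $\gamma$ be a critical element of $X$.
Since $d\ge3$, we may assume after reversing time that $\dim W^s(\gamma)\ge2$.
By the stable manifold theorem, for large $n$ the continuation $\gamma_n$ of
$\gamma$ has a forward invariant local stable manifold $W_n$, and these
manifolds converge to that of $\gamma$. Moreover,
\begin{equation}\label{eq:stable}
\dist(\Phi^n_t(z),\gamma_n)\le Ce^{-\lambda t}\dist(z,\gamma_n),
\qquad z\in W_n,\ t\ge0,
\end{equation}
with $C,\lambda>0$ independent of $n$. A thin set has empty interior in $W_n$.
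So there are points $y_n\in(W_n\cap G_n)\setminus\gamma_n$ converging to a
regular point $y$ of $X$.

Along the trajectory of $y_n$ the function $\tau_n$ is periodic, hence bounded.
Therefore $g_n$ maps $\gamma_n=\omega(y_n)$ into itself, and being injective,
onto itself. So $g_n$ changes distances to $\gamma_n$ by a factor between $1/K$
and $K$. Take $z=\Phi^n_{js_n}(y_n)$ with $j$ large. Then $z$ and $g_n(z)$ lie
in $W_n\setminus\gamma_n$, and one is the image of the other under the flow for
time $|\tau_n(y_n)|$. By~\eqref{eq:stable},
$1/K\le Ce^{-\lambda|\tau_n(y_n)|}$. Thus $\tau(y)=\lim\tau_n(y_n)$ is finite.

We have shown that $g=\Phi_\tau$, so $X\in\cT^r$. If the Euler characteristic of
$M$ is non-zero, every field has a zero. If $r=1$, Pugh's general density
theorem~\cite{Pugh} says that for a generic field the critical elements are
dense in the non-wandering set, which is non-empty. In both cases $\cT^r$ is
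residual. \qed

\subsection{Part (B)}
Let $\cU\subset\VF$ be open and non-empty. By (A) we may assume that $r\ge2$ and
that no field in $\cR\cap\cU$ has a critical element. For such a field $Y$,
Proposition~\ref{pr:adm} and compactness give, for each $L$, a number $N$ with
$G^{r-1}_{L,N}(Y)=M$.

Take $Y_0\in\cR\cap\cU$ and $\delta_0>0$ such that $\cU$ contains the closed
ball of radius $2\delta_0$ about $Y_0$. Put $R=\|Y_0\|_1+3\delta_0$,
$\delta_n=2^{-n}\delta_0$, and $L_n=L(n,\delta_n,R)$. Choose $N_1$ with
$G^{r-1}_{L_1,N_1}(Y_0)=M$, and let $\eps_0=1$, $\cV_0=\VF$.

For $n\ge1$ we construct a field $Y_n\in\cR$ with
$\|Y_n-Y_{n-1}\|_r\le2\delta_n$, numbers $N_{n+1}\ge N_n$ and
$0<\eps_n\le\eps_{n-1}/2$, and a closed $C^1$-ball $\cV_n\subset\cV_{n-1}$ in
$\VF$ centered at $Y_n$. With $T_n=2(N_n+n+1)$, every $Y\in\cV_n$ will have the
following properties:
\begin{enumerate}
\item[(i)] $G^{r-1}_{L_{n+1},N_{n+1}}(Y)=M$;
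\item[(ii)] $\dist(\Phi^Y_t(y),\Phi^Y_{t'}(y))>2\eps_n$ whenever $y\in M$,
$|t|,|t'|\le T_{n+1}$, and $|t-t'|\ge2^{-n}$;
\item[(iii)] $\dist\bigl(g(y),\Phi^Y_{[-T_n,T_n]}(y)\bigr)<\eps_n$ for all
$y\in M$ and $g\in\cZ_n(Y)$;
\item[(iv)] no $C^{r-1,1}$ function with oscillation at least $1$, and with
derivatives of orders $1,\dots,r$ essentially bounded by $n$, is invariant under
a map $\Phi^Y_s$ with $s\in[1/n,n]$.
\end{enumerate}
By compactness, all four conditions are $C^1$-open. First choose $N_{n+1}$ and
then $\eps_n$ so that (i) and (ii) hold for $Y_{n-1}$. This is possible because
$Y_{n-1}$ has no critical elements. Next apply Theorem~\ref{th:pert} to
$Y_{n-1}$ with $K=n$ and $\delta=\delta_n$. Since
$G^{r-1}_{L_n,N_n}(Y_{n-1})=M$ and $r\ge2$, it yields fields satisfying (iii)
that are arbitrarily $C^1$-close to $Y_{n-1}$. A further arbitrarily small
perturbation gives $Y_n\in\cR$, which satisfies (iv) by
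Proposition~\ref{pr:inv}. Now take $\cV_n$ small enough.

The fields $Y_n$ converge in $\VF$ to some $X\in\cU\cap\bigcap\cV_n$. By (ii),
$X$ has no critical elements. Let $g$ be a $C^r$ diffeomorphism commuting with
$\Phi^X_s$, $s>0$. Then $g\in\cZ_n(X)$ for all $n\ge n_0$, say. For $y\in M$,
property (iii) gives $t_n\in[-T_n,T_n]$ with
$\dist(g(y),\Phi^X_{t_n}(y))<\eps_n$. By (ii), $|t_{n+1}-t_n|<2^{-n}$. Hence
$t_n$ converges to some $t$ with $|t|\le T_{n_0}+2$, and $g(y)=\Phi^X_t(y)$.

By Lemmas~\ref{lm:exist} and~\ref{lm:smooth}, $g$ has a $C^r$ shift function
$\tau$ on $M$. All trajectories are non-closed, so $\tau\circ\Phi^X_s=\tau$.
Applying (iv) to multiples of $\tau$, we see that $\tau$ is constant. Thus
$X\in\cT^r\cap\cU$. \qed

\section{The remaining cases}\label{s:rem}
For $r\ge2$ and zero Euler characteristic we have proved that $\cT^r$ is dense,
but not that it is residual. The critical element enters the proof of (A) only
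in step (3), where it excludes $\tau\equiv\pm\infty$. So $\cT^r$ is residual in
the open set of fields having a hyperbolic critical element. We do not know
whether it is residual outside the closure of that set.

Our method does not reach $r=\infty$. The field $Z_\rho$ of
section~\ref{s:prooflemma} is small in $C^r$ but not in $C^{r+1}$, and it
obstructs commuting maps only through their derivatives of order exactly $r$.
For the same reason, when $r\ge2$, Theorem~\ref{th:main} makes no claim about
commuting diffeomorphisms that are merely $C^1$.

\end{document}
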